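\documentclass[a4paper, 10pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[round]{natbib}
\usepackage[hidelinks]{hyperref}
\usepackage{thmtools}
\usepackage{thm-restate}

\DeclareMathOperator{\OPT}{OPT}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\fv}{fv}
\DeclareMathOperator{\uv}{uv}
\DeclareMathOperator{\opdef}{def}
\DeclareMathOperator{\ovl}{over}
\DeclareMathOperator{\spare}{spare}
\DeclareMathOperator{\load}{load}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\buy}{buy}
\newcommand{\mass}[1]{\lVert #1 \rVert}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\title{Approximating Weighted Flow Time and General Scheduling\\ on Parallel Processors}
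\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle
\begin{abstract}
We consider the general scheduling problem on $m$ identical processors.
Each of $n$ jobs has a release time, a processing volume, and a nondecreasing cost function of its completion time.
Jobs may be preempted and migrated, and the total cost is to be minimized.
Weighted flow time and weighted tardiness are special cases.
A constant-factor approximation is known if all release times are equal \citep{bansal_batra}.
For arbitrary release times the problem has remained open, and to our knowledge no factor substantially below the trivial $n$ was known even for weighted flow time.
We give a deterministic $\mathcal{O}(\log^{38} n \cdot \log P)$-approximation in quasi-polynomial time, where $P$ is the total processing volume.
For every fixed $\epsilon > 0$, the same algorithm yields an $\mathcal{O}(n^{\epsilon} \log P)$-approximation in polynomial time.
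The number of processors is part of the input, and we use neither additional speed nor additional processors.
\end{abstract}

\section{Introduction}
A system that serves jobs arriving over time is judged by how long the jobs have to wait, and some jobs matter more than others.
The standard measure is the weighted flow time, the weighted sum of the times between release and completion.
Other applications charge for tardiness, for missed deadlines, or for a power of the flow time.
The \emph{general scheduling problem} covers all of these objectives by giving every job its own nondecreasing cost function.

Solving this problem amounts to choosing cheap deadlines that can be met.
On a single processor, deadlines can be met if no time interval is overloaded, which leads to a geometric covering problem.
On several processors a job cannot run in parallel with itself, and the overloaded part of the time axis can be a union of many intervals.
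There are exponentially many such unions, and postponing one deadline may be useless unless many others are postponed with it.

\paragraph{Previous work}
The general scheduling problem was introduced for a single processor by \citet{bansal_pruhs}, who gave an $\mathcal{O}(\log\log P)$-approximation.
\citet{arw_gsp} obtained a factor of $2+\epsilon$ in quasi-polynomial time.
For weighted flow time on a single processor, the constant-factor approximations of \citet{bgk} and \citet{fkl} were followed by an approximation scheme \citep{arw_ptas}.

On parallel processors, \citet{leonardi_raz} approximate the \emph{unweighted} flow time within $\mathcal{O}(\log\min\{n/m, \Delta\})$, where $\Delta$ is the ratio of the largest to the smallest processing volume.
\citet{garg_kumar} prove hardness of approximation within $\Omega(\sqrt{\log \Delta/\log\log \Delta})$ for flow time on parallel processors.
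With weights, online algorithms face polynomial lower bounds \citep{ckz}, while constant factors are possible on processors that are slightly faster than those of the optimum, see e.g.\ \citet{agk}.

General cost functions on parallel processors were first studied by \citet{moseley}.
He showed that no bounded factor is possible without preemption and migration unless $\mathrm{P}=\mathrm{NP}$, and he gave an $\mathcal{O}(\log\log P)$-approximation for jobs that are all released at time $0$.
\citet{bansal_batra} improved this to a constant.
Both results rest on the fact that, with a common release time, only prefixes of the time axis have to be checked for overload.
\citet{bansal_batra} point out that no good linear relaxation is known for arbitrary release times, and they pose finding one as an open question.
For arbitrary release times, minimizing the largest cost of a job gives a factor of $n$.
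We are not aware of a substantially better guarantee for an arbitrary number of processors, even for weighted flow time and even in quasi-polynomial time.

\paragraph{Contribution}
We show that arbitrary release times admit a polylogarithmic approximation.
Our algorithm has an integer parameter $K$ with $2 \le K \le n$.
It returns a schedule of cost
\[
  \mathcal{O}(K \log^{37} n \cdot \log P) \cdot \OPT
\]
in time $n^{\mathcal{O}(\log n/\log K)}$ times a polynomial in the input size (Theorems~\ref{thm:approx} and~\ref{thm:time}).
The two results of the abstract follow with $K \approx \log n$ and $K \approx n^{\epsilon/2}$.
We have not tried to optimize the exponent.
Whether a polylogarithmic factor is possible in polynomial time remains open.
Also, our algorithm solves a sequence of linear programs, and we do not exhibit a single relaxation with a small integrality gap.

Our starting point is the analysis of greedy power-down scheduling by \citet{bidlingmaier}, which also has to cope with unions of intervals.
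There, an extremal schedule is shown to have nested \emph{critical sets} in which only forced volume is processed.
A job that runs in a critical set must therefore run whenever it can outside this set.
These jobs bridge the gaps of the set, and they are used to realign the schedule for the purpose of the analysis.

We use this structure in a continuous form, in which every job runs exactly above a certain level.
In Section~\ref{sec:structure} we deduce that the jobs crossing a point in time can be arranged in few linear orders, along which each job can pass work on to its successors.
This turns the choice of deadlines into the problem of buying arcs of a flow network.
In general digraphs, that problem is as hard as Label Cover \citep{cckk}.
Our networks, however, consist of free directed paths arranged along a shallow tree.
In Section~\ref{sec:realign} we show that every flow in such a network can be realigned into a shallow series-parallel form at small extra cost.
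These two steps are our main technical contribution.

A solution of series-parallel form can be found with known techniques.
We round a tree-shaped linear program from the top down as in \citet{gkr}, and we bound the congestion by exponential moments as in \citet{guo}.
\citet{blr} give a general framework of this kind with the same type of trade-off between time and quality.
We include a direct proof for the case we need.

\paragraph{Formal Problem Statement}
An instance consists of $m \ge 1$ identical processors and a set $J$ of $n \ge 2$ jobs.
Job $j$ has an integer release time $r_j \ge 0$, an integer processing volume $p_j \ge 1$, and a nondecreasing cost function $g_j \colon \mathbb{N}_0 \to \mathbb{N}_0 \cup \{\infty\}$ that can be evaluated in polynomial time.
All numbers are encoded in binary, and $P \coloneqq \sum_j p_j$.
A schedule processes job $j$ for $p_j$ units of time after $r_j$.
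Jobs may be preempted and migrated at integer times.
At any time, a processor runs at most one job and a job runs on at most one processor.
The cost of a schedule with completion times $C_j$ is $\sum_j g_j(C_j)$, and we assume that the minimum cost $\OPT$ is finite.
Logarithms are to base $2$ unless stated otherwise.

Weighted flow time is the case $g_j(t) = w_j \max\{0, t - r_j\}$.
Here our bounds also hold against schedules that preempt at arbitrary times.
Indeed, rounding their completion times up to integers at most doubles the cost, and integer deadlines that can be met at all can be met with preemptions at integer times, as we recall below.

\paragraph{Candidate deadlines}
A vector of deadlines is \emph{feasible} if some schedule meets all of them.
By a standard rounding \citep{bansal_pruhs}, few deadlines per job suffice.
The proofs of Lemmas~\ref{lem:candidates}, \ref{lem:levels}, and~\ref{lem:rounding} are in the appendix.

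\begin{restatable}{lemma}{lemcandidates}\label{lem:candidates}
In polynomial time we can either find a schedule of cost $0$, or compute prices $\pi_k > 0$ and integer deadlines $d_{j,k} \ge r_j + p_j$ for $j \in J$ and $0 \le k \le \lceil 2\log n\rceil$ such that
\begin{enumerate}
\item $g_j(d_{j,k}) \le g_j(r_j+p_j) + \pi_k$ for all $j$ and $k$, and
\item there are indices $k(j)$ for which the deadlines $d_{j,k(j)}$ are feasible and $\sum_j \pi_{k(j)} \le 3\OPT$.
\end{enumerate}
\end{restatable}

From now on we assume the second outcome.
We cut the time axis at all times $r_j$, $r_j+p_j$, and $d_{j,k}$, and we call the resulting bounded intervals \emph{slots}.
We append slots of length $1$ until the number of slots is a power of two.
The set of slots is $T$, and $\mass{Q}$ is the total length of a set $Q \subseteq T$.
Repeated halving of $T$ yields the binary tree of \emph{dyadic intervals}.
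The \emph{size} of a dyadic interval $v$ is its number of slots, and $v^-$ and $v^+$ are its left and right half.
We put
\[
 L \coloneqq 1 + \lceil \log \max\{n, |T|\} \rceil = \Theta(\log n).
\]

\paragraph{Pre-schedules and deficiency}
Let $d$ be a vector of deadlines $d_j \ge r_j+p_j$, each of which is a slot boundary.
The \emph{execution interval} $E_j$ is the set of slots within $[r_j,d_j)$.
A \emph{pre-schedule} for $d$ consists of amounts $x_{jt} \in [0,\mass{t}]$ with $x_{jt}=0$ for $t \notin E_j$ and $\sum_t x_{jt} = p_j$.
It may use more than $m$ processors.
We write
\[
  \vol(t) \coloneqq \textstyle\sum_j x_{jt}, \qquad
  \ovl(t) \coloneqq \max\{0, \vol(t) - m\mass{t}\}, \qquad
  \spare(t) \coloneqq \max\{0, m\mass{t} - \vol(t)\},
\]
and we extend these functions to sets of slots by summation.
The \emph{deficiency} $\opdef(d)$ is the minimum of $\ovl(T)$ over all pre-schedules for $d$.

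In the flow network of \citet{horn}, job $j$ supplies up to $p_j$ units, sends up to $\mass{t}$ units to each $t \in E_j$, and slot $t$ absorbs up to $m\mass{t}$ units.
The maximum flow has value $P - \opdef(d)$, because deleting the overload of a pre-schedule leaves a flow and every flow can be completed to a pre-schedule.
Hence $\opdef(d)$ is an integer between $0$ and $P$, and it is $0$ if $d$ can be met.
Conversely, if $\opdef(d)=0$, we obtain a schedule from an integral maximum flow by applying the wrap-around rule of \citet{mcnaughton} in every slot.

\paragraph{Properties of a least overloaded pre-schedule}
\begin{definition}
A pre-schedule is \emph{levelled} if there are numbers $a_j$ for $j \in J$ and $b_t$ for $t \in T$ such that $x_{jt} = \mass{t}\cdot\min\{1,\max\{0,b_t-a_j\}\}$ whenever $t \in E_j$.
\end{definition}

If a job runs in a slot with $b_t \le \theta$, then it runs throughout every slot $t'$ of its execution interval with $b_{t'} \ge \theta+1$.
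The nested sets $\{t \mid b_t \le \theta\}$ thus take the place of the critical sets of \citet{bidlingmaier}.

\begin{restatable}{lemma}{lemlevels}\label{lem:levels}
A levelled pre-schedule with $\ovl(T)=\opdef(d)$, together with rational numbers $a_j$ and $b_t$, can be computed in polynomial time.
\end{restatable}

\section{Algorithm}\label{sec:algorithm}
Algorithm~\ref{alg:extend} starts with the earliest conceivable deadlines and postpones some of them in every iteration.
It decides which deadlines to postpone by buying arcs in a network of the following kind.

\begin{definition}\label{def:chain}
A \emph{chain network} is a digraph with a source $\alpha$, a sink $\omega$, arc capacities $u_e \in [0,\infty]$, and arc costs $c_e \ge 0$, together with a rooted tree, such that the following holds.
\begin{enumerate}
\item The vertices are partitioned into \emph{chains}. A chain is a single vertex or a directed path whose arcs have infinite capacity and cost $0$.
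\item Every chain is assigned to a node of the tree, which is the \emph{home} of the chain and of its vertices.
\item The two ends of every arc have \emph{comparable} homes, i.e.\ one home is an ancestor of the other. Every node counts as its own ancestor.
\end{enumerate}
The \emph{width} of the network is the largest number of chains whose homes lie on one root-leaf path.
A set $B$ of arcs has cost $\sum_{e \in B} c_e$, and it \emph{supports} the value $\Phi$ if there is an $\alpha$-$\omega$ flow of value $\Phi$ that respects the capacities and uses only arcs of $B$.
\end{definition}

\begin{theorem}\label{thm:buy}
Let $G$ be a chain network of width $W$ with at most $N$ vertices and at most $N$ arcs, and let $2 \le K \le N$ be an integer.
Suppose that some arc set of cost $C$ supports a given value $\Phi>0$.
Then a deterministic procedure $\buy(G,\Phi,K)$ finds an arc set of cost $\mathcal{O}(K\log^2 N)\cdot C$ that supports $\Omega(\Phi/(W\log^4 N))$.
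It runs in time $N^{\mathcal{O}(\log N/\log K)}$ times a polynomial in the encoding length.
\end{theorem}

For deadlines $d$ with $D \coloneqq \opdef(d)>0$, we will construct a chain network that we call the \emph{extension network}.
Some of its arcs carry \emph{labels} $(j,k)$, which stand for postponing the deadline of $j$ to $d_{j,k}$.
The cost of an arc is the sum of the prices $\pi_k$ of its labels.
We will show that the network has the following three properties.

\begin{lemma}\label{lem:width}
The extension network has $n^{\mathcal{O}(1)}$ vertices and arcs, has width $\mathcal{O}(L^8)$, and can be constructed in polynomial time.
\end{lemma}

\begin{lemma}\label{lem:sound}
Let $B$ be an arc set of the extension network that supports $\Phi$.
Replacing $d_j$ by $\max\{d_j,d_{j,k}\}$ for every label $(j,k)$ on an arc of $B$ decreases the deficiency by $\Omega(\Phi/L^8)$.
\end{lemma}

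\begin{lemma}\label{lem:complete}
The extension network has an arc set of cost $\mathcal{O}(L^7)\cdot\OPT$ that supports $D/(2^{11}L^8)$.
\end{lemma}

\begin{algorithm}[ht]
\caption{Deadline extension with parameter $K$}\label{alg:extend}
\begin{algorithmic}
\State compute the prices and candidate deadlines of Lemma~\ref{lem:candidates}
\State $d_j \gets r_j+p_j$ for all $j \in J$
\While{$\opdef(d)>0$}
  \State compute a levelled pre-schedule for $d$ with $\ovl(T)=\opdef(d)$
  \State $G \gets$ the extension network of this pre-schedule
  \State $B \gets \buy\bigl(G,\ \opdef(d)/(2^{11}L^8),\ K\bigr)$
  \State $d_j \gets \max\{d_j,d_{j,k}\}$ for every label $(j,k)$ on an arc of $B$
\EndWhile
\State \Return a schedule that meets the deadlines $d$
\end{algorithmic}
\end{algorithm}

We prove Lemmas~\ref{lem:width} to~\ref{lem:complete} in Section~\ref{sec:structure} and Theorem~\ref{thm:buy} in Section~\ref{sec:realign}.

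\section{Structure of the Levelled Pre-Schedule}\label{sec:structure}
In this section we fix deadlines $d$ with $D=\opdef(d)>0$ and a pre-schedule $x$ as in Lemma~\ref{lem:levels}.

\subsection{Points, Holes, and Links}
We identify slot $t$ with the set of \emph{points} $(t,z)$ with $z \in [b_t-1,b_t]$, and we spread the mass $\mass{t}$ uniformly over these points.
The mass of a set $X$ of points is $\mass{X}$.
Sets of mass zero are ignored throughout.

Job $j$ \emph{occupies} the point $(t,z)$ if $t \in E_j$ and $z>a_j$.
Since $x$ is levelled, the points of $t$ occupied by $j$ have mass exactly $x_{jt}$.
A \emph{hole} of $j$ with respect to a deadline $d' \ge d_j$ is a point of a slot within $[r_j,d')$ that $j$ does not occupy.
Work of $j$ can be moved from occupied points to holes.
We organize the possible moves by the dyadic interval whose midpoint they cross.

\begin{definition}\label{def:family}
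Let $v$ be a dyadic interval of size at least $2$.
A \emph{family} at $v$ designates one half of $v$ as its \emph{entry side} and the other half as its \emph{exit side}.
Each side is partitioned into dyadic intervals of equal size, called \emph{blocks}; the two sides may use different sizes.
The family is either \emph{free} or has an \emph{index} $k$.
Within the family, holes of a job $j$ refer to the deadline $d_j$ in the first case and to $\max\{d_j,d_{j,k}\}$ in the second case.

The members of the family are called \emph{links}, and there is at most one link per job.
A link $\ell$ consists of a job $j(\ell)$, an entry block with a set $X_\ell$ of its points that are occupied by $j(\ell)$, and an exit block with a set $Y_\ell$ of its points that are holes of $j(\ell)$.
We require the following.
\begin{enumerate}
\item[(F1)] The sets $X_\ell$ of links with the same entry block are nested, and so are the sets $Y_\ell$ of links with the same exit block.
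\item[(F2)] For each side there are a \emph{height} function of the form $\eta(t,z)=z+\eta_t$ and a \emph{threshold} $\theta_\ell$ for every link with the following property. If, on this side, the block of $\ell'$ is strictly closer to the midpoint of $v$ than the block of $\ell$, then $j(\ell)$ occupies all points of height greater than $\theta_\ell$ in the block of $\ell'$, and all other points of this block are holes of $j(\ell)$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:families}
In polynomial time we can construct, at every dyadic interval $v$ of size at least $2$, $\mathcal{O}(L^2)$ free families and $\mathcal{O}(L^2)$ families of each index $k$, such that the following holds.
\begin{enumerate}
\item Let $t \in E_j$, and let $t' \neq t$ be a slot within $[r_j,\max\{d_j,d_{j,k}\})$. Then $j$ has a link $\ell$, in a free family or a family of index $k$, such that $X_\ell$ contains all points of $t$ occupied by $j$ and $Y_\ell$ contains all points of $t'$ not occupied by $j$.
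\item For every $k$, each job has $\mathcal{O}(L^3)$ links in families of index $k$.
\end{enumerate}
\end{lemma}
\begin{proof}
The maximal dyadic intervals contained in a prefix or suffix of a dyadic interval partition it and have distinct sizes.
We call them its \emph{pieces}.
Let $e_j$ be the last slot of $E_j$, and let $E^k_j$ be the set of slots within $[d_j,d_{j,k})$.
We use three types of families, with one family for every pair of sizes $s,s'$ that are at most the size of $v^-$.
In every type, the entry block of a link is a piece $I$ of size $s$, and $X_\ell$ is the set of all points of $I$ that the job occupies.
Within one block these sets are nested according to the values $a_j$, which is the first half of (F1).

\emph{Type 0 (free).}
Either half of $v$ may be the entry side.
Job $j$ has a link if the intersection of $E_j$ with the entry side has a piece $I$ of size $s$, and its intersection with the exit side has a piece $I'$ of size $s'$.
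The exit block is $I'$, and $Y_\ell$ is the set of holes of $j$ in $I'$.
These sets are again nested.
All blocks between $I$ and $I'$ lie in $E_j$, so (F2) holds on both sides with $\eta(t,z)=z$ and $\theta_\ell=a_j$.

\emph{Type 1 (index $k$).}
The entry side is $v^-$.
Consider a job $j$ with $e_j \in v^+$, and let $w \subseteq v^+$ be the dyadic interval of size $s'$ that contains $e_j$.
The job has a link if $s' \ge 2$, $e_j \in w^-$, and the suffix $E_j \cap v^-$ of $v^-$ has a piece $I$ of size $s$.
The exit block is $w$, and $Y_\ell$ consists of all points of $E^k_j \cap w^+$.
This is a prefix of $w^+$, so (F1) holds.
All blocks between $I$ and $w$ lie in $E_j$, so (F2) holds as for Type 0.

\emph{Type 2 (index $k$).}
The entry side is $v^-$, and $v^+$ is the only exit block.
Consider a job $j$ with $e_j \in v^-$ and $E^k_j \cap v^+ \ne \emptyset$, and let $w \subseteq v^-$ be the dyadic interval of size $s'$ that contains $e_j$.
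If $s'=1$, we put $w^- \coloneqq w$; otherwise we require $e_j \in w^+$.
The job has a link if the suffix $E_j \cap w^-$ of $w^-$ has a piece $I$ of size $s$.
The set $Y_\ell$ consists of all points of the prefix $E^k_j \cap v^+$ of $v^+$.
So (F1) holds, and (F2) is vacuous on the exit side.

For the entry side, number the dyadic intervals of size $s'$ from left to right, and let $\iota(t)$ be the number of the one that contains $t$.
Choose $A>0$ with $A>\max_t b_t-\min_j a_j$, and put $\eta(t,z)=z-A\iota(t)$ and $\theta_\ell=a_j-A\iota(e_j)$.
Let $I'$ be the entry block of another link, to the right of $I$.
If $I' \subseteq w$, then $I' \subseteq w^-$ and hence $I' \subseteq E_j$, and on $I'$ the condition $\eta>\theta_\ell$ means $z>a_j$.
Otherwise $I'$ lies to the right of $w$ and hence in $E^k_j$.
Then all its points are holes of $j$, and their height is below $\theta_\ell$ by the choice of $A$.
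This proves (F2).

For the first claim, let $v$ be the smallest dyadic interval containing $t$ and $t'$.
If $t' \in E_j$, use Type 0.
If $t' \in E^k_j$ and $e_j \in v^+$, use Type 1, where $w$ is the smallest dyadic interval containing $e_j$ and $t'$.
If $t' \in E^k_j$ and $e_j \in v^-$, use Type 2, where $w$ is the smallest dyadic interval containing $t$ and $e_j$.
In each case $I$ is the piece containing $t$.
The second claim holds because $j$ has links of Types 1 and 2 only at the at most $L$ dyadic intervals that contain $e_j$.
\end{proof}

\subsection{Ordering the Links}
Fix a family at $v$ and a number $\mu>0$.
A link is \emph{$\mu$-wide} if $\mass{X_\ell} \ge 2\mu$ and $\mass{Y_\ell} \ge 2\mu$.
For such a link, let $\beta_\ell$ be the smallest number such that the points of $Y_\ell$ of height greater than $\beta_\ell$ have mass $\mu$.
Removing these points from $Y_\ell$ leaves the \emph{exit core} $Y^\circ_\ell$.
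Symmetrically, removing the lowest points of $X_\ell$, of total mass $\mu$, leaves the \emph{entry core} $X^\circ_\ell$.
Note that $Y_\ell \subseteq Y_{\ell'}$ implies $\beta_\ell \le \beta_{\ell'}$.
Hence the exit cores in one block are nested, and likewise the entry cores.

We write $\ell \Rightarrow \ell'$ if $v$ contains a set of points of mass $\mu$ that are holes of $j(\ell)$ and are occupied by $j(\ell')$.
We call this set a \emph{witness}.
Through a witness, the first job can pass work on to the second one.

\begin{lemma}\label{lem:order}
For each of the following two conditions, the $\mu$-wide links of a family can be partitioned in polynomial time into at most $2L$ linearly ordered classes, such that the condition holds whenever $\ell$ precedes or equals $\ell'$ in a class.
\begin{itemize}
\item \emph{Exit condition:} $\ell \Rightarrow \ell'$, or all points of $Y^\circ_{\ell'}$ are holes of $j(\ell)$.
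\item \emph{Entry condition:} $\ell \Rightarrow \ell'$, or all points of $X^\circ_{\ell}$ are occupied by $j(\ell')$.
\end{itemize}
\end{lemma}
\begin{proof}
We treat the exit condition, so all blocks, heights, and thresholds refer to the exit side.
The condition holds for $(\ell,\ell')$ in each of the following cases.
\begin{enumerate}
\item[(a)] The links have the same block and $Y_\ell \supseteq Y_{\ell'}$.
\item[(b)] The block of $\ell$ is farther from the midpoint and $\theta_\ell \ge \beta_{\ell'}$. By (F2), all points of $Y^\circ_{\ell'}$ are then holes of $j(\ell)$.
\item[(c)] The block of $\ell$ is closer to the midpoint and $\beta_\ell \ge \theta_{\ell'}$. By (F2), job $j(\ell')$ then occupies $Y_\ell \setminus Y^\circ_\ell$, which is a witness for $\ell \Rightarrow \ell'$.
\end{enumerate}
Give the at most $2n$ numbers $\theta_\ell,\beta_\ell$ distinct ranks in increasing order.
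Ties among the $\beta_\ell$ are broken by increasing $\mass{Y_\ell}$, and all remaining ties arbitrarily.
For two links with the same block, $\rank(\beta_\ell)>\rank(\beta_{\ell'})$ then implies $Y_\ell \supseteq Y_{\ell'}$.

Let $Z_\ell$ be the smallest dyadic interval of ranks that contains $\rank(\theta_\ell)$ and $\rank(\beta_\ell)$.
These two ranks lie in different halves of $Z_\ell$.
Call $\ell$ \emph{positive} if $\rank(\theta_\ell)$ lies in the upper half, and \emph{negative} otherwise.
A class consists of the links with the same sign and the same size of $Z_\ell$, so there are at most $2L$ classes.
Within a class, any two intervals $Z_\ell$ are equal or disjoint.
We sort a class first by decreasing $Z_\ell$.
Links with equal $Z_\ell$ are sorted by the distance of their block from the midpoint, decreasingly in a positive class and increasingly in a negative class.
Remaining ties are sorted by decreasing $\rank(\beta_\ell)$.

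Let $\ell$ precede $\ell'$.
If $Z_\ell \ne Z_{\ell'}$, then both ranks of $\ell$ exceed both ranks of $\ell'$, so one of (a), (b), (c) applies.
Now let $Z_\ell=Z_{\ell'}$.
If the blocks are equal, then (a) applies.
If they differ and the class is positive, then $\rank(\theta_\ell)$ lies in the upper and $\rank(\beta_{\ell'})$ in the lower half, so (b) applies.
If they differ and the class is negative, then $\rank(\beta_\ell)$ lies in the upper and $\rank(\theta_{\ell'})$ in the lower half, so (c) applies.

For the entry condition, apply the same argument to the entry side with heights and thresholds negated and with the roles of holes and occupied points exchanged, and then reverse every class.
\end{proof}

\subsection{The Extension Network}
The tree of the network is the tree of dyadic intervals.
The vertices $\alpha$ and $\omega$ have their home at the root, and every slot $t$ is a vertex whose home is its leaf.
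Each of these vertices is a chain by itself.
For every slot there are an arc $(\alpha,t)$ of capacity $\ovl(t)$ and an arc $(t,\omega)$ of capacity $\spare(t)$.

The rest of the network consists of \emph{gadgets}, which share only slot vertices.
A gadget buys jobs in teams, because a single job can take at most $\mass{t}$ units out of a slot $t$.
Let $\lambda$ be one plus the total number of links in all families.
The \emph{scales} are the $\mathcal{O}(L)$ numbers $\mu \in \{D/2, D/4, \ldots\}$ with $\mu>D/(8\lambda)$.
There is one gadget for every choice of
\begin{itemize}
\item a family, say at $v$, and a scale $\mu$,
\item two powers of two $\kappa,\kappa' \in [1,n]$,
\item one of the two conditions of Lemma~\ref{lem:order}, where the exit condition is allowed if $\kappa \ge \kappa'$ and the entry condition is allowed if $\kappa \le \kappa'$, and
\item one of the classes of $\mu$-wide links for this condition.
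\end{itemize}
The links of this class are the links of the gadget, and their \emph{positions} $1,2,\ldots$ are given by the order of the class.
Let $\bar n$ be the least power of two with $\bar n \ge n$.
A \emph{range} is a dyadic interval of $\{1,\ldots,\bar n\}$.
The gadget has the following parts.

\emph{Spine.}
There is a chain $s_1 \to \cdots \to s_{\bar n}$ with home $v$.

\emph{Entry chains.}
For every entry block $I$ that has links, number these links $\ell_1,\ell_2,\ldots$ such that $X^\circ_{\ell_1} \subseteq X^\circ_{\ell_2} \subseteq \cdots$, and put $X^\circ_{\ell_0} \coloneqq \emptyset$.
There is a chain $y_1 \to y_2 \to \cdots$ with home $I$ and one vertex per link.
For every slot $t \in I$ and every $i$ there is an arc $(t,y_i)$ of capacity $\kappa\mass{(X^\circ_{\ell_i}\setminus X^\circ_{\ell_{i-1}})\cap t}$.
Thus the arcs from $t$ to $y_1,\ldots,y_i$ have total capacity $\kappa\mass{X^\circ_{\ell_i}\cap t}$.

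\emph{Entry teams.}
Let $R$ be a range that contains the positions of at least $\kappa$ links of the block $I$.
Among these links, the $\kappa$ highest-numbered ones form the \emph{entry team} of $(I,R)$.
If $\ell_i$ is the lowest-numbered member of the team, there is a \emph{team arc} $(y_i,s_{\max R})$ of capacity $\kappa\mu$.

\emph{Exit chains and exit teams.}
These are the mirror image.
The links of an exit block $I'$ are numbered by increasing exit cores, and there is a chain $\cdots \to y'_2 \to y'_1$ with home $I'$.
For $t \in I'$, the arc $(y'_i,t)$ has capacity $\kappa'\mass{(Y^\circ_{\ell_i}\setminus Y^\circ_{\ell_{i-1}})\cap t}$.
The exit team of $(I',R)$ consists of the $\kappa'$ highest-numbered links of $I'$ with positions in $R$, if there are that many.
If $\ell_i$ is its lowest-numbered member, its team arc is $(s_{\min R},y'_i)$ and has capacity $\kappa'\mu$.

\emph{Labels.}
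If the family has index $k$, a team arc carries the label $(j(\ell),k)$ for every member $\ell$ of the team.
No other arc has labels.

\begin{proof}[Proof of Lemma~\ref{lem:width}]
Every arc joins vertices with comparable homes by construction.
At every dyadic interval there are $\mathcal{O}(L^3)$ families, and every family has $\mathcal{O}(L^4)$ gadgets.
A root-leaf path has at most $L$ nodes.
Only gadgets at these nodes have chains with homes on the path, and each of them has at most two such chains.
Hence the width is $\mathcal{O}(L^8)$.
Every gadget has $\mathcal{O}(n(|T|+L))$ arcs.
All point sets involved consist of at most one interval per slot, so the cores and capacities can be computed in polynomial time.
\end{proof}

We will use twice that every link belongs to $\mathcal{O}(L^3)$ gadgets, and that in each of them it belongs to at most $L$ entry teams and at most $L$ exit teams.

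\subsection{From Flows to Deadlines and Back}
\begin{proof}[Proof of Lemma~\ref{lem:sound}]
Take a flow of value $\Phi$ on $B$.
We translate its restriction to one gadget into moves of work.
We assume that the gadget uses the exit condition, so that $\kappa \ge \kappa'$.
The other case is the mirror image.

The flow in the gadget decomposes into paths.
Each path leads from a slot $t$ through an entry team arc, the spine, and an exit team arc to a slot $t'$.
We split its amount evenly among the $\kappa\kappa'$ pairs $(\ell,\ell')$ of a member $\ell$ of the entry team and a member $\ell'$ of the exit team.
By the direction of the spine, $\ell$ precedes or equals $\ell'$.
If all points of $Y^\circ_{\ell'}$ are holes of $j(\ell)$, we move the share of the pair \emph{directly}, as work of $j(\ell)$, from $t$ to $t'$.
Otherwise $\ell \Rightarrow \ell'$, and we move it \emph{indirectly}.
This means that we move work of $j(\ell)$ from $t$ into a witness, spread in proportion to mass, and the same amounts of work of $j(\ell')$ from the witness to $t'$.
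In both cases the net effect on the volumes is a transfer from $t$ to $t'$.

Fix a link $\ell$ with job $j$ and a slot $t$.
Let $\bar x_{jt}$ be the mass of the holes of $j$ in $t$.
Work of $j$ leaves or enters $t$ in the following ways.
\begin{enumerate}
\item \emph{It leaves $t$ at the start of a path.}
Then $\ell$ is in the entry team, so the path leaves the entry chain no later than at the vertex of $\ell$.
All such paths from $t$ carry at most $\kappa\mass{X^\circ_\ell\cap t} \le \kappa x_{jt}$ in total.
The share of $\ell$ is $1/\kappa$ of this, so at most $x_{jt}$ leaves.
\item \emph{It enters $t$ at the end of an indirect move.}
Then $\ell$ is in the exit team.
By the symmetric argument, at most $\bar x_{jt}$ enters.
\item \emph{It enters $t$ at the end of a direct move.}
Consider the links of the exit block containing $t$ whose exit cores consist of holes of $j$, and let $\ell'$ be the highest-numbered one.
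The exit team of the path contains one of these links, so the path enters the exit chain at the vertex of $\ell'$ or later.
All such paths carry at most $\kappa'\mass{Y^\circ_{\ell'}\cap t} \le \kappa'\bar x_{jt}$ to $t$.
The share of $\ell$ is at most $1/\kappa \le 1/\kappa'$ of this, so at most $\bar x_{jt}$ enters.
\item \emph{It enters or leaves $t$ inside a witness.}
The link is in at most $L$ entry teams, and each of them gives it a share of at most $\mu$.
A witness that consists of holes of $j$ has at most the fraction $\bar x_{jt}/\mu$ of its mass in $t$.
So at most $L\bar x_{jt}$ enters.
In the same way, the exit teams of $\ell$ cause at most $Lx_{jt}$ to leave.
\end{enumerate}
Work of $j$ is moved only if $\ell$ belongs to a team whose arc is in $B$.
Hence it only enters slots before the new deadline of $j$.

The pair $(j,t)$ is affected only by gadgets at the at most $L$ dyadic intervals containing $t$.
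There, job $j$ has $\mathcal{O}(L^4)$ links in total, so $\mathcal{O}(L^7)$ gadgets affect the pair.
Altogether, for some $\Gamma=\mathcal{O}(L^8)$ with $\Gamma \ge 1$, at most $\Gamma x_{jt}$ work of $j$ leaves $t$ and at most $\Gamma(\mass{t}-x_{jt})$ enters.
Carrying out all moves scaled by $1/\Gamma$ therefore gives a pre-schedule for the new deadlines.
By flow conservation, $\vol(t)$ decreases by $1/\Gamma$ times the flow on $(\alpha,t)$ and increases by $1/\Gamma$ times the flow on $(t,\omega)$.
By the capacities of these arcs, the total overload becomes $D-\Phi/\Gamma$.
\end{proof}

For the converse, take the indices $k(j)$ of Lemma~\ref{lem:candidates}.
Call a link $\ell$ \emph{optimal} if its family is free or has index $k(j(\ell))$.
Let $B^*$ consist of all arcs without labels, together with those team arcs whose block and range contain at least as many optimal links as the team has members.
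The members themselves need not be optimal.

\begin{lemma}\label{lem:gadgetflow}
Let $Q \subseteq T$, let $\mu$ be a scale, and let $\mathcal{S}$ be a set of optimal links of one family with $\mass{X_\ell\cap Q} \ge 2\mu$ and $\mass{Y_\ell\setminus Q} \ge 2\mu$ for all $\ell \in \mathcal{S}$.
Then the arcs of $B^*$ in the gadgets of this family and scale can carry a flow of value $|\mathcal{S}|\mu/(256L^8)$ from $Q$ to $T\setminus Q$.
\end{lemma}
\begin{proof}
Let $\sigma \coloneqq |\mathcal{S}| > 0$ and $\Lambda \coloneqq 4L^4$.
Every link of $\mathcal{S}$ is $\mu$-wide and satisfies $\mass{X^\circ_\ell\cap Q} \ge \mu$ and $\mass{Y^\circ_\ell\setminus Q} \ge \mu$.

There are powers of two $\kappa_0,\kappa'_0$ and a set $\mathcal{S}_1 \subseteq \mathcal{S}$ of at least $\sigma/L^2$ links such that, for each of them, the number of links of $\mathcal{S}$ in its entry block lies in $[\kappa_0,2\kappa_0)$ and the number in its exit block lies in $[\kappa'_0,2\kappa'_0)$.
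Let $\kappa$ be the largest power of two that is at most $\lceil \kappa_0/(2\Lambda)\rceil$, and define $\kappa'$ from $\kappa'_0$ in the same way.
Choose a condition that is allowed for $\kappa,\kappa'$.
One of its classes contains a set $\mathcal{S}_2 \subseteq \mathcal{S}_1$ of at least $\sigma/(2L^3)$ links.
We use the gadget of this class.

Consider a median position of $\mathcal{S}_2$.
The positions up to the median form at most $L$ ranges, and so do the positions from the median on.
Hence there are ranges $R$ and $R'$ with $\max R \le \min R'$, each of which contains at least $\sigma/\Lambda$ links of $\mathcal{S}_2$.

Call an entry block \emph{good} if it has at least $\kappa_0/(2\Lambda)$ links of $\mathcal{S}_2$ in $R$.
The links of $\mathcal{S}_2$ use at most $\sigma/\kappa_0$ entry blocks.
So at least $\sigma/(2\Lambda)$ of its links in $R$ belong to good blocks, and there are at least $\sigma/(4\Lambda\kappa_0)$ good blocks.

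A good block $I$ has at least $\kappa$ links of $\mathcal{S}_2$ in $R$.
Thus the entry team of $(I,R)$ exists and its arc lies in $B^*$.
Since the team consists of the $\kappa$ highest-numbered links, the core of its lowest-numbered member contains the core of some link of $\mathcal{S}_2$.
This core has mass at least $\mu$ in $Q$.
Therefore $Q$ can send $\kappa\mu$ units through the entry chain of $I$ and the team arc to $s_{\max R}$.
Different blocks use different arcs.
As $\kappa \ge \kappa_0/(4\Lambda)$, the set $Q$ can send $\sigma\mu/(16\Lambda^2)$ units to $s_{\max R}$.
By symmetry, $s_{\min R'}$ can send the same amount to $T\setminus Q$, and the spine connects these two vertices.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:complete}]
Charge the cost of a labelled arc of $B^*$ to the optimal links in its block and range.
Each of these links $\ell$ is charged at most $\pi_{k(j(\ell))}$.
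A job has $\mathcal{O}(L^3)$ optimal links outside the free families.
Each of them lies in $\mathcal{O}(L^3)$ gadgets and is charged at most $2L$ times per gadget.
By Lemma~\ref{lem:candidates}, the cost of $B^*$ is $\mathcal{O}(L^7)\cdot\OPT$.

Now consider an $\alpha$-$\omega$ cut, and let $Q$ be the set of slots on the side of $\alpha$.
The deadlines $d^*_j \coloneqq \max\{d_j,d_{j,k(j)}\}$ are feasible.
Let $E^*_j$ be their execution intervals.
Following \citet{antoniadis} and \citet{bidlingmaier}, we consider the \emph{forced volume} and the \emph{unnecessary volume}
\[
 \fv(j,Q) \coloneqq \max\{0,\ p_j-\mass{E^*_j\setminus Q}\}, \qquad
 \uv(j,Q) \coloneqq \textstyle\sum_{t\in Q}x_{jt}-\fv(j,Q).
\]
Every schedule that meets $d^*$ processes at least $\fv(j,Q)$ units of $j$ in $Q$, so $\sum_j\fv(j,Q) \le m\mass{Q}$.
Hence $\sum_j\uv(j,Q) \ge \vol(Q)-m\mass{Q}=\ovl(Q)-\spare(Q)$, that is,
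\begin{equation}\label{eq:cut}
 \ovl(T\setminus Q)+\spare(Q)+\textstyle\sum_j\uv(j,Q) \ge D.
\end{equation}
Observe that $\uv(j,Q)$ is the minimum of the mass that $j$ occupies in $Q$ and the mass of its holes outside $Q$ with respect to $d^*_j$.
So we can match mass $\uv(j,Q)$ of the former points to the latter.
By Lemma~\ref{lem:families}, every matched pair lies in $X_\ell\times Y_\ell$ for some optimal link $\ell$ of $j$, and such a link accounts for matched mass at most $\min\{\mass{X_\ell\cap Q},\mass{Y_\ell\setminus Q}\}$.
Put $\nu_\ell \coloneqq \min\{\mass{X_\ell\cap Q},\mass{Y_\ell\setminus Q},D\}$.
Summing over all optimal links, we obtain $\sum_\ell\nu_\ell \ge \min\{D,\sum_j\uv(j,Q)\}$.
Thus~\eqref{eq:cut} remains true if $\sum_j\uv(j,Q)$ is replaced by $\sum_\ell\nu_\ell$.

The links with $\nu_\ell<D/(2\lambda)$ contribute at most $D/2$ to this sum.
For every other optimal link there is a scale $\mu$ with $2\mu \le \nu_\ell<4\mu$.
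We group these links by family and scale and apply Lemma~\ref{lem:gadgetflow} to every group.
Different groups use different gadgets, so the flows can be added, and they all cross the cut.
The arcs of $B^*$ that leave the side of $\alpha$ therefore have total capacity at least
\[
 \ovl(T\setminus Q)+\spare(Q)+\frac{\sum_\ell\nu_\ell-D/2}{2^{10}L^8}\ \ge\ \frac{D}{2^{11}L^8}.
\]
The lemma follows from the max-flow min-cut theorem.
\end{proof}

\section{Realignment of Flows in Chain Networks}\label{sec:realign}
We now prove Theorem~\ref{thm:buy}.
The proof does not refer to scheduling, and its notation is local.
Put
\[
 h \coloneqq \lceil\log_K N\rceil, \qquad
 r \coloneqq \lceil\log(36K^hN)\rceil, \qquad
 q \coloneqq hr, \qquad
 M \coloneqq 8Wq, \qquad
 F \coloneqq 36WqK^h.
\]
Since $N \le K^h \le N^2$, we have $h,r=\mathcal{O}(\log N)$.
Let $B^*$ be an arc set of cost $C$ that supports $\Phi$.
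We may assume that it contains all chain arcs.
We scale the capacities such that $\Phi=2F$, and then we delete all arcs of capacity less than $1$.
Every cut loses at most $N \le F$, so $B^*$ still supports $F$.

\subsection{Plans}
A flow of value $K^i$ can be sent along a path in which every step is either one arc of sufficient capacity or $K$ parallel flows of value $K^{i-1}$.
A plan is the fractional version of this recursion, normalized to one unit of flow.

\begin{definition}\label{def:plan}
Let $0 \le i \le h$.
Let $G_i$ be the multigraph that consists of the arcs $e$ with $u_e \ge K^i$ and, if $i \ge 1$, of one additional \emph{shortcut} for every ordered pair of distinct vertices.
An \emph{$i$-plan} $\Pi$ from $x$ to $y$ consists of an $x$-$y$ flow $f$ of value $1$ in $G_i$, without capacity constraints, and of a safe $(i-1)$-plan $\Pi_\sigma$ between the ends of every shortcut $\sigma$ with $f_\sigma>0$.
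Its load on an arc $e$ and its cost are
\[
 \load_e(\Pi) \coloneqq f_e+\sum_\sigma f_\sigma\load_e(\Pi_\sigma), \qquad
 \cost(\Pi) \coloneqq \sum_e \frac{f_ec_e}{K^i}+\sum_\sigma f_\sigma\cost(\Pi_\sigma).
\]
The $i$-plan is \emph{safe} if $K^{i+1}\load_e(\Pi) \le 3u_e$ for all arcs $e$.
\end{definition}

We can \emph{mix} $i$-plans with the same ends, i.e.\ form a convex combination.
To do so, we combine their flows, and for every shortcut we mix its plans in proportion to the flow they contribute.
By induction on $i$, load and cost combine linearly, and hence a mixture of safe plans is safe.
By adding the flows instead, we can \emph{concatenate} an $i$-plan from $x$ to $y$ with one from $y$ to $z$.
Then loads and costs add up.

\begin{restatable}{lemma}{lemrounding}\label{lem:rounding}
Suppose that there is an $h$-plan $\Pi$ from $\alpha$ to $\omega$ with $K^h\load_e(\Pi) \le 3u_e$ for all $e$.
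Then, without knowing $\Pi$, we can deterministically find an arc set of cost at most $3K^h\cost(\Pi)$ that supports $K^h/(3(h+2)\ln(3N))$.
This takes time $N^{\mathcal{O}(h)}$ times a polynomial in the encoding length.
\end{restatable}

It remains to show that a cheap plan exists.

\subsection{Gathering and Pooling}
We transform a flow on $B^*$ into a plan in stages $i=0,\ldots,h-1$.
The algorithm never carries out this realignment.
Throughout stage $i$ we write $U \coloneqq K^{i+1}$.

A \emph{segment} is an $i$-plan whose two ends have comparable homes.
A \emph{walk} is a sequence of segments in which each one starts where the previous one ends.
A \emph{state} is an $\alpha$-$\omega$ flow in a multigraph with three kinds of edges:
\begin{itemize}
\item \emph{raw arcs}, which are arcs of $B^*$ of capacity at least $K^i$,
\item \emph{finished segments}, which are safe, and
\item \emph{loose walks}.
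\end{itemize}
We call the flow on an edge its \emph{amount}.
The \emph{loose amount} of a state is the sum of the amounts of its loose walks.
The cost of a state is the sum of amount times cost over all segments, including those inside walks.
Raw arcs are not charged.
The load of a state is defined in the same way, except that a raw arc $e$ also adds its amount to the load on $e$.
We only consider loads on arcs of finite capacity, so chain arcs contribute neither load nor cost.

To \emph{absorb} an amount $\varphi$ of a raw arc $e$ means to move this amount to the segment that consists of $e$ alone.
This keeps the load and increases the cost by $\varphi c_e/K^i$.
Cancelling flow around cycles makes a state acyclic and increases no amount.

The goal of a stage is to make the loose amount small.
Any $U$ units of flow between the same two vertices form a safe plan, as long as the load is at most $3u$.
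The first lemma gathers the ends of the loose walks in few vertices.
The second lemma uses the chains to form bundles of $U$ units.

\begin{lemma}[Gathering]\label{lem:gather}
A state with loose amount $\Lambda$ can be turned into an acyclic state of the same value in which all loose walks start and end in a set $S$ of at most $2+2\Lambda/(MU)$ vertices.
No load and no amount of a raw arc increases, and the cost increases by at most $2MKC$.
\end{lemma}
\begin{proof}
Cancel cycles and decompose the state into weighted $\alpha$-$\omega$ paths.
For every path and every loose walk on it, place a token with the weight of the path at the end of the walk.
The tokens have total weight $\Lambda$.
Process the vertices in topological order.
If the tokens at the current vertex weigh at least $MU$, or if the vertex is $\omega$, add it to $S$ and remove these tokens.
Otherwise move each of them along the next edge of its path.
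This adds at most $1+\Lambda/(MU)$ vertices to $S$, and the tokens that cross any one edge weigh less than $MU$.
Repeat the process backwards with new tokens, which begin at the starts of the loose walks and move towards $\alpha$.

Cut every path at the vertices of $S$ into sections.
Turn every section that contains a loose walk into a single loose walk, absorbing its raw arcs with the weight of the path.
The other sections stay as they are.
A section has no vertex of $S$ in its interior.
Hence every absorbed arc of a section was crossed by a token of the same path, forwards or backwards.
So at most the amount $2MU$ of each raw arc $e$ is absorbed, at cost at most $2MKc_e$.
\end{proof}

\begin{lemma}[Pooling]\label{lem:pool}
Consider an acyclic state of load at most $3u$ in which all loose walks start and end in $S$.
It can be turned into a state of the same value with loose amount at most $2|S|WqU$.
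Its loads and its cost grow by a factor of at most $1+1/q$.
Among the raw arcs, only chain arcs get larger amounts.
\end{lemma}
\begin{proof}
On every loose walk, consider the ends of its segments and choose one whose home has minimum depth.
Consecutive ends have comparable homes, so the walk cannot leave the subtree of this home without visiting a home of smaller depth.
The chosen home is therefore an ancestor of the homes of both ends of the walk.
Split the walk at the chosen vertex into a \emph{prefix} and a \emph{suffix}, and discard empty ones.

Group the prefixes by their start $x \in S$ and by the chain on which they end.
The home of this chain is an ancestor of the home of $x$, so there are at most $|S|W$ groups.
We reduce the loose amount of every group to at most $qU$.

Consider a group of larger amount.
Sort its prefixes by their ends, in the direction of the chain.
Splitting amounts where necessary, divide them into consecutive batches $A_1,\ldots,A_p$ of amount $U$ each, except that $A_p$ may be smaller.
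Then $p>q$.
For $k<p$, let $z_k$ be the last chain vertex at which a prefix of $A_k$ ends.
Prolong all prefixes of $A_k$ along the chain to $z_k$, concatenate their segments, and mix the results in proportion to their amounts.
This gives a segment $\Pi_k$ from $x$ to $z_k$.
The batch $A_k$ causes the load $U\load_e(\Pi_k)$ on $e$, and this is at most $3u_e$.
Hence $\Pi_k$ is safe.
Moreover, all ends of later batches can be reached from $z_k$ along the chain.

We keep $A_1,\ldots,A_q$ as loose walks and replace the other batches by finished segments.
The amount of $A_{q+1}$ is sent in equal parts through $\Pi_1,\ldots,\Pi_q$.
For $k \ge q+2$, the amount of $A_k$ is sent through $\Pi_{k-1}$.
In both cases the flow continues along raw chain arcs to its original ends, so flow conservation is maintained.
The contribution of each of the first $q$ batches to load and cost grows by a factor of at most $1+1/q$, and the contribution of the other batches does not grow.

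The suffixes are treated in the same way with all directions reversed.
\end{proof}

\begin{lemma}\label{lem:plan}
There is an $h$-plan $\Pi$ from $\alpha$ to $\omega$ with $K^h\cost(\Pi) \le 4qKC$ and $K^h\load_e(\Pi) \le 3u_e$ for all $e$.
\end{lemma}
\begin{proof}
At the beginning of stage $i$ we have a flow of value at most $F$ that consists of segments and of raw arcs of capacity at least $K^i$.
For $i=0$ this is a flow of value $F$ on $B^*$ that respects the capacities, with all arcs raw.
Stage $i$ has the following steps.
\begin{enumerate}
\item Completely absorb every raw arc with $u_e<U$. Its amount has never increased and is thus at most $u_e$, so this step costs at most $KC$. Declare every segment to be a loose walk and cancel cycles. The loose amount is now at most $FN$.
\item Perform $r$ rounds, each consisting of Lemma~\ref{lem:gather} followed by Lemma~\ref{lem:pool}.
\item Cancel cycles, decompose the state into paths, and delete all paths that contain a loose walk.
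\item Replace every finished segment by the $(i+1)$-plan that consists of a single shortcut with this segment as its plan. This is allowed because the segment is safe, and it changes neither load nor cost.
\end{enumerate}
There are $hr=q$ rounds in all stages together, and loads grow only by pooling.
So the load is always at most $(1+1/q)^qu \le 3u$, as Lemma~\ref{lem:pool} requires.

One round turns the loose amount $\Lambda$ into at most
\[
 2\Bigl(2+\frac{2\Lambda}{MU}\Bigr)WqU=4WqU+\frac{\Lambda}{2}.
\]
After Step 2, the loose amount is therefore at most $8WqU+FN/2^r \le 9WqU$, and Step 3 reduces the value of the flow by at most this much.
The total loss over all stages is at most $9Wq(K+\cdots+K^h) \le 18WqK^h=F/2$.
The final flow thus has a value $F' \ge 18WqK^h$.

Steps 1 and the gathering steps add at most $hKC+2qMKC$ to the cost.
Together with the pooling steps, the final cost is at most $3(hK+2qMK)C$.
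The final flow is acyclic and its raw arcs have capacity at least $K^h$.
We absorb them as $h$-plans at cost at most $F'C/K^h$.
Then we concatenate the segments along each path of a decomposition and mix the paths.
The result is an $h$-plan $\Pi$ whose load and cost are those of the flow divided by $F'$.
Since $F' \ge K^h$, the bound on the load follows, and
\[
 K^h\cost(\Pi) \le \frac{3(hK+16Wq^2K)}{18Wq}\,C+C \le 4qKC. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:buy}]
By Lemmas~\ref{lem:rounding} and~\ref{lem:plan}, we find an arc set of cost at most $12qKC=\mathcal{O}(K\log^2N)\cdot C$ within the stated time.
Since $\Phi=72WqK^h$ after scaling, this set supports
\[
 \frac{\Phi}{216\,Wq\,(h+2)\ln(3N)}=\Omega\Bigl(\frac{\Phi}{W\log^4N}\Bigr). \qedhere
\]
\end{proof}

\subsection{Approximation Guarantee}
\begin{theorem}\label{thm:approx}
For every integer $K$ with $2 \le K \le n$, Algorithm~\ref{alg:extend} stops after $\mathcal{O}(\log^{28}n\cdot\log P)$ iterations and returns a schedule of cost $\mathcal{O}(K\log^{37}n\cdot\log P)\cdot\OPT$.
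\end{theorem}
\begin{proof}
Consider an iteration with deficiency $D$.
By Lemma~\ref{lem:width} we can apply Theorem~\ref{thm:buy} with $n \le N \le n^{\mathcal{O}(1)}$ and $W=\mathcal{O}(L^8)$.
By Lemma~\ref{lem:complete} its hypothesis holds for $\Phi=D/(2^{11}L^8)$ and $C=\mathcal{O}(L^7)\cdot\OPT$.
Hence the set $B$ costs $\mathcal{O}(KL^9)\cdot\OPT$ and supports $\Omega(D/L^{20})$.
By Lemma~\ref{lem:sound}, the iteration decreases the deficiency by $\Omega(D/L^{28})$.
The deficiency is an integer and initially at most $P$, so it is zero after $\mathcal{O}(L^{28}\log P)$ iterations.

The final deadline of job $j$ is either $r_j+p_j$, or it is $d_{j,k}$ for a label $(j,k)$ whose price was paid in some iteration.
By Lemma~\ref{lem:candidates}, the returned schedule costs at most $\sum_jg_j(r_j+p_j)$ plus the total cost of all sets $B$.
The first term is at most $\OPT$, and the second is $\mathcal{O}(KL^{37}\log P)\cdot\OPT$.
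\end{proof}

\section{Running Time}\label{sec:time}
\begin{theorem}\label{thm:time}
Algorithm~\ref{alg:extend} is deterministic and runs in time $n^{\mathcal{O}(\log n/\log K)}$ times a polynomial in the input size.
In particular, the general scheduling problem with release times on identical processors, and hence weighted flow time, has
\begin{enumerate}
\item an $\mathcal{O}(\log^{38}n\cdot\log P)$-approximation in time $n^{\mathcal{O}(\log n/\log\log n)}$ times a polynomial, and
\item an $\mathcal{O}(n^\epsilon\log P)$-approximation in polynomial time for every fixed $\epsilon \in (0,1]$.
\end{enumerate}
\end{theorem}
\begin{proof}
By Theorem~\ref{thm:approx} the number of iterations is polynomial in the input size.
Only the integer deadlines are carried from one iteration to the next, so the encoding lengths of the rational numbers do not accumulate.
Apart from $\buy$, every step takes polynomial time by Lemmas~\ref{lem:candidates}, \ref{lem:levels}, and~\ref{lem:width}.
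The time for $\buy$ is given by Theorem~\ref{thm:buy} with $N=n^{\mathcal{O}(1)}$.
The two special cases follow with $K=\max\{2,\lceil\log n\rceil\}$ and $K=\lceil n^{\epsilon/2}\rceil$.
\end{proof}

\section*{Appendix}
\lemcandidates*
\begin{proof}
We may restrict ourselves to schedules that end by $H \coloneqq \max_jr_j+P$, since a unit of time after the last release in which all processors are idle can be removed.
Let $z$ be the minimum of $\max_jg_j(C_j)$ over all schedules.
We can test a bound on $z$ by giving every job the latest deadline up to $H$ that respects the bound and computing a maximum flow.
So $z$ can be found by doubling and binary search.
If $z=0$, we have found a schedule of cost $0$.

Otherwise $0<z \le \OPT \le nz$.
Put $\pi_k \coloneqq 2^kz/n$, so that the largest price is at least $nz$.
Let $d_{j,k}$ be the largest integer in $[r_j+p_j,H]$ at which $g_j$ is at most $\pi_k$, or $r_j+p_j$ if there is none.
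This gives the first property.
For an optimal schedule with completion times $C^*_j \le H$, let $k(j)$ be the smallest index with $\pi_{k(j)} \ge g_j(C^*_j)$.
Then $d_{j,k(j)} \ge C^*_j$ and $\pi_{k(j)} \le 2g_j(C^*_j)+z/n$, which gives the second property.
\end{proof}

\lemlevels*
\begin{proof}
Compute some pre-schedule of overload $\opdef(d)$ from a maximum flow, and let $V_t$ be its volume in slot $t$.
Among all pre-schedules with these volumes, let $x$ minimize $\sum_j\sum_{t\in E_j}x_{jt}^2/(2\mass{t})$.
A convex quadratic program with rational data and linear constraints can be solved exactly in polynomial time \citep{ktk}.

Since all constraints are linear, there are Lagrange multipliers $a_j$ for the equations $\sum_tx_{jt}=p_j$ and $-b_t$ for the equations $\sum_jx_{jt}=V_t$.
This means that every $x_{jt}$ with $t \in E_j$ minimizes $\xi^2/(2\mass{t})+(a_j-b_t)\xi$ over $\xi \in [0,\mass{t}]$.
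The minimizer is $\mass{t}\cdot\min\{1,\max\{0,b_t-a_j\}\}$, so $x$ is levelled.
Once $x$ is known, each of these conditions is a linear equation or inequality in $b_t-a_j$.
Hence suitable numbers $a_j$ and $b_t$ can be found by linear programming.
\end{proof}

\lemrounding*
\begin{proof}
\emph{Finding a plan.}
We use a linear program with one flow $f^s$ in $G_{h-|s|}$ for every sequence $s$ of at most $h$ shortcuts.
For the empty sequence, $f^s$ is an $\alpha$-$\omega$ flow of value $1$.
For a sequence $s\sigma$, the flow $f^{s\sigma}$ connects the ends of $\sigma$ and has value $f^s_\sigma$.
Let $\Lambda^s_e$ be the sum of $f^{s'}_e$ over all sequences $s'$ that begin with $s$, including $s$ itself.
For all arcs of finite capacity we require
\[
 K^h\Lambda^{\emptyset}_e \le 3u_e \qquad\text{and}\qquad K^{h-|s|}\Lambda^{s\sigma}_e \le 3u_ef^s_\sigma \quad\text{for all sequences } s\sigma,
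\]
and we minimize $\sum_s\sum_ef^s_ec_e/K^{h-|s|}$.
A plan as in the lemma gives a solution of the same cost, by multiplying the flows along every sequence.
Conversely, dividing each flow of a solution by its value, and ignoring everything below a flow of value $0$, gives such a plan of at most the same cost.
The program has $N^{\mathcal{O}(h)}$ variables and constraints.
So we may assume that $\Pi$ is known.

\emph{Random expansion.}
We expand an $i$-plan as follows.
Decompose its flow into simple paths and cycles, and pick one path with probability equal to its amount.
For an arc $e$ on the path, buy $e$ and reserve $K^i$ units on it.
For a shortcut $\sigma$ on the path, expand $\Pi_\sigma$ independently $K$ times and add up the $K$ vectors of reservations.
The reservation $\rho$ of the whole expansion is the coordinatewise maximum of the reservations of the steps of the path.

By induction, the capacities $\rho$ admit a flow of value $K^i$ between the ends of the plan.
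Indeed, this holds for every single step, and a cut that separates the ends of the path separates the ends of one of its steps.
Also by induction, the expected cost of the purchases, counted with multiplicity, is at most $K^i$ times the cost of the plan.

\emph{Congestion.}
Fix an arc $e$ of finite capacity and put $\delta_i \coloneqq 1/(h+1-i)$.
Then $\delta_{i-1}+\delta_{i-1}^2 \le \delta_i \le 1$ for $1 \le i \le h$.
We define a number $\Psi_e \ge 1$ for every step and every expansion of an $i$-plan.
For the step $e$ it is $1+\delta_0K^i/(3u_e)$, and for a step along any other arc it is $1$.
For a shortcut it is the product of the values of its $K$ expansions.
For an expansion it is $1$ plus the sum of $\Psi_e-1$ over its steps.
An $i$-plan uses $e$ as a step only if $K^i \le u_e$.
By Bernoulli's inequality and induction, we therefore always have
\begin{equation}\label{eq:psi}
 \Psi_e \ge (1+\delta_0)^{\rho_e/(3u_e)}.
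\end{equation}
We claim that the expansion of an $i$-plan $\Pi'$ satisfies
\[
 \mathbb{E}[\Psi_e] \le 1+\delta_i\,\frac{K^i\load_e(\Pi')}{3u_e}.
\]
Consider a shortcut $\sigma$ and put $\zeta \coloneqq K^i\load_e(\Pi_\sigma)/(3u_e)$.
Since $\Pi_\sigma$ is safe, we have $\zeta \le 1$.
By independence and induction, the expected value of this step is at most
\[
 (1+\delta_{i-1}\zeta/K)^K \le \exp(\delta_{i-1}\zeta) \le 1+(\delta_{i-1}+\delta_{i-1}^2)\zeta \le 1+\delta_i\zeta.
\]
Every arc or shortcut lies on the chosen path with probability at most its flow, so summing over all possible steps proves the claim.
For the $h$-plan $\Pi$, it gives $\mathbb{E}[\Psi_e] \le 2$.

\emph{Derandomization.}
Let $c$ be the cost of all purchases, counted with multiplicity.
The random variable
\[
 \frac{c}{K^h\cost(\Pi)}+\frac1N\sum_{e \colon u_e<\infty}\Psi_e
\]
has expectation at most $3$.
If $\cost(\Pi)=0$, then $c=0$ always and we omit the first term.
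We fix the path choices from the top down, each time without increasing the conditional expectation.
Since $c$ and $\Psi_e$ are built from sums and from products of independent terms, these conditional expectations can be evaluated exactly by recursion.
There are $(KN)^{\mathcal{O}(h)}=N^{\mathcal{O}(h)}$ choices to make.

The outcome satisfies $c \le 3K^h\cost(\Pi)$ and $\Psi_e \le 3N$ for every arc of finite capacity.
By~\eqref{eq:psi} and $\ln(1+\delta_0) \ge 1/(h+2)$, we obtain $\rho_e \le 3(h+2)\ln(3N)\,u_e$.
Dividing a flow of value $K^h$ within the reservations by $3(h+2)\ln(3N)$ thus gives a flow on the bought arcs that respects the capacities.
\end{proof}

\end{document}
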